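# Exceptional Non-Hermitian Metals of Any Knot Type at Optimal Hopping Range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every knot with $n$ crossings is the entire degeneracy set of a two-band non-Hermitian lattice model with hopping range $O(n^{1/3})$, and that this order is optimal. The same holds for links. Earlier constructions need a range at least linear in $n$ in the worst case. The exceptional line and its Fermi–Seifert surface survive all perturbations of comparable range up to a strength that does not depend on the knot. The knot can be identified by single-photon interferometry from $O(n)$ momenta and $O(n\log n)$ photons, without preparing eigenstates, and $\Omega(n)$ photons are necessary. The construction also shows that the ropelength of a knot is at most linear in its crossing number.

*Introduction.—* The band degeneracies of a three-dimensional non-Hermitian (NH) crystal generically form closed curves. These exceptional lines (ELs) can be knotted, and the open Fermi surfaces attached to them are then Seifert surfaces [1–3]. Wang *et al.* [4] simulated such metals with single photons. They observed a trefoil and a Hopf link on selected momentum planes by preparing eigenstates of a known Hamiltonian, and they tested particular constant perturbations.

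Jiang *et al.* [5] have since given tight-binding models for arbitrary knots, using the polynomials that Bode and Dennis associate with a braid [6]. The hopping range is set by the degree of the polynomial and can grow at least linearly with the number $n$ of crossings. For the $(2,n)$ torus knot it is about $n/2$ [5]. To our knowledge, it has remained open how long a range a knot requires, whether complicated knots must be fragile, and how many measurements determine the knot type.

Here we answer the first two questions up to constant factors and the third up to a logarithm. The work is theoretical. Complete proofs are given in the Supplemental Material.

*Theoretical framework.—* A two-band Bloch Hamiltonian has range $R$ if

$$H(\mathbf k)=\sum_{\mathbf r\in\mathbb Z^3,\ |\mathbf r|_\infty\le R}h_{\mathbf r}\,e^{i\mathbf k\cdot\mathbf r}=d_0\sigma_0+\mathbf d\cdot\boldsymbol\sigma ,\tag{1}$$

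with arbitrary complex $2\times2$ matrices $h_{\mathbf r}$. We write $\|H\|$ for the maximum over $\mathbf k$ of the operator norm. The gap is governed by

$$\Delta=\mathbf d\cdot\mathbf d=\tfrac14(E_+-E_-)^2 .\tag{2}$$

The bands touch where $\Delta=0$. The Fermi surface, $\mathrm{Re}(E_+-E_-)=0$, is the set where $\Delta\in(-\infty,0]$. If $0$ is a regular value of $\Delta$, then $\mathbf d\neq0$ at every degeneracy, so all degeneracies are exceptional.

Take a diagram of an oriented link $L$, and let $S$ be the surface that Seifert's algorithm produces from it. The *size* $n$ of the diagram is its number of crossings plus its number of crossing-free components. For a nontrivial knot, $n$ can be taken to be the crossing number.

We say that $H$ *realizes* $(L,S)$ if $0$ is a regular value of $\Delta$ and an isotopy of the Brillouin zone carries the ELs and the Fermi surface to a copy of $(L,S)$ inside a ball. In particular, there are no further degeneracies. A realization of range $R$ with $\|H\|\le1$ is *$\mu$-stable* if $H+V$ realizes the same pair for every $V$ of range $2R$ with $\|V\|\le\mu$.

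*Knotted ELs at optimal range.—* Our main result is the following.

**Theorem 1.** *There are absolute constants $A,\delta>0$ with the following property. For every link diagram of size $n$ there is a two-band Hamiltonian $H$ with $\|H\|\le1$ and range $R=\lceil An^{1/3}\rceil$ such that $H+V$ realizes $(L,S)$ for every smooth matrix function $V(\mathbf k)$ with*

$$\|V\|+R^{-1}\max_j\|\partial_{k_j}V\|\le\delta .\tag{3}$$

No symmetry or Hermiticity is assumed of $V$. By Bernstein's inequality, these models are $(\delta/3)$-stable. The exponent $1/3$ cannot be lowered.

**Theorem 2.** *(a) A link realized at range $R$ has bridge number at most $384R^3$. Hence, for each $n$, some knot with at most $n$ crossings requires $R\ge(n/1152)^{1/3}$.*

*(b) At most $(1+2/\mu)^{8(2R+1)^3}$ links have a $\mu$-stable realization of range $R$.*

There are $\Omega(2^n)$ prime knots with $n$ crossings [7]. Part (b) therefore shows that, at fixed stability, all but an exponentially small fraction of them need a range of order $n^{1/3}$.

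A model of range $R$ resolves about $R^3$ cells of the Brillouin zone. Theorem 1 thus amounts to fitting $S$, with features of unit size, into a cube of volume $O(n)$. We represent $S$ by ribbons along a planar graph and lift the vertices to a paraboloid. A convex piece containing $N$ edges can then be cut by a plane through only $O(\sqrt N)$ ribbons. By convexity, the two parts are reconnected by just four braids of a simple kind. These fit into cables whose width is much smaller than $N^{1/3}$, so the overhead summed over all scales is a constant factor. Each ribbon carries two ELs of opposite vorticity, so the phase of $\Delta$ never accumulates large gradients.

The cuts come from the circle separators of Miller, Teng, Thurston and Vavasis [8]. The volume accounting follows circuit layout theory [9], where knotting plays no role. Diao, Ernst, Por and Ziegler [10] applied divide and conquer to knots and proved that the ropelength, the least length of unit-radius rope that ties a knot, is $O(n\ln^5n)$. They left open whether it is $O(n)$, and a recent account still lists their bound as the best known [11]. The convex decomposition and the cables remove the logarithms.

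**Corollary.** *A link with a diagram of size $n$ can be tied with unit-radius rope of length $O(n)$ inside a cube of side $O(n^{1/3})$.*

*Interferometric identification.—* Consider an interferometer of the type used in Ref. [4], with the passive operation $U'=e^{-1/2}e^{-iH(\mathbf k)/2}$ in one arm. A heralded photon enters that arm with polarization $|q\rangle$, and the reference arm with polarization $|p\rangle$ and phase $\phi$. After recombination, the two output probabilities are $P_\pm=\frac14\big\|U'|q\rangle\pm e^{i\phi}|p\rangle\big\|^2$. Hence

$$P_+-P_-=\mathrm{Re}\big[e^{-i\phi}\langle p|U'|q\rangle\big].\tag{4}$$

Horizontal and vertical polarizations with $\phi=0,\pi/2$ give eight settings that determine $U'$. This standard measurement needs no eigenstates and is well conditioned on the ELs.

**Theorem 3.** *Let $H$ be an unknown $\mu$-stable Hamiltonian of known range $R$, with $0<\mu\le1$. Measure at $(3R)^3$ fixed momenta with $O(\mu^{-2}R^3\log(2R/\beta))$ photons in total. With probability at least $1-\beta$, the data yield an explicit Hamiltonian that realizes the same link and Fermi surface as $H$.*

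*For the models of Theorem 1 and $\beta=1/3$, this is $O(n)$ momenta and $O(n\log n)$ photons. Any protocol with a bounded number of outcomes per photon needs $\Omega(n)$ photons to identify their knot types with probability $2/3$.*

*Conclusion.—* The hopping range needed for an exceptional knot scales as the cube root of its crossing number, and complexity need not reduce stability. Our constants are very large and have not been optimized, so the models of Refs. [2,5] remain preferable for small knots. We have treated only translation-invariant perturbations, and we have not bounded the classical cost of naming a reconstructed knot. Whether the logarithm in the photon count can be removed remains open.

---

# Supplemental Material

All constants are independent of the link. We use coordinates $(x,y,z)$ on a rescaled momentum space. The $z$ axis is vertical, and diagrams are projections along $y$.

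## A. Fields with a prescribed Fermi surface

For a smooth complex function $F$, let $S(F)=F^{-1}((-\infty,0])$, cooriented by $\nabla\,\mathrm{Im}F$. Let $\sigma(\nabla F)$ be the smaller singular value of the real $2\times3$ Jacobian. For $M\ge1$, call $F$ *$M$-tame* if:

1. $|F|,|\nabla F|,|\nabla^2F|\le M$, in operator norms;
2. $\sigma(\nabla F)\ge1/M$ wherever $|F|\le1/M$;
3. $|\nabla\,\mathrm{Im}F|\ge1/M$ wherever $F$ is within $1/M$ of $(-\infty,0]$.

These conditions are pointwise, so gluing $M$-tame fields does not increase $M$. Sections B–D prove the following statement.

**Proposition S1.** *There are absolute constants $M,\Lambda$ such that every diagram of size $n$ admits an $M$-tame field $F$ on a cube of side $\ell=(12\Lambda n)^{1/3}$, equal to $1$ near the boundary, with $S(F)$ isotopic to $S$.*

Any single compact cooriented surface $\Sigma$ has a field that is tame for some $M$. Extend $\Sigma$ slightly beyond its boundary, and take tubular coordinates $(p,u)$, with $u$ the normal coordinate. Choose a compactly supported $g(p)\ge0$ with $\Sigma=\{g\ge1\}$, $\partial\Sigma=\{g=1\}$, and $dg\ne0$ on $\partial\Sigma$. Choose a narrow even bump $\rho\ge0$ with $\rho(0)=1$. Set

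$$F=1-g(p)\rho(u)(1-iu),\tag{S1}$$

and $F=1$ elsewhere. If $\mathrm{Re}F\le0$, then $g\rho\ge1$, so $\mathrm{Im}F=g\rho u$ vanishes only at $u=0$. Thus $S(F)=\Sigma$ and $F^{-1}(0)=\partial\Sigma$. On $\Sigma$ we have $\partial_u\mathrm{Im}F\ge1$, and on $\partial\Sigma$ we have $dF=-dg+i\,du$. Compactness gives tameness.

For a thin vertical ribbon parallel to the $xz$ plane, Eq. (S1) gives a function $\psi(x,y)$. We fix it once, with $\psi=1$ outside the disk of radius $1/10$. The conjugate $\bar\psi$ describes the opposite coorientation. If $\Sigma$ ends in such ribbons, we choose the tubular coordinates so that $F$ is a translate of $\psi$ or $\bar\psi$ near each end.

## B. Cutting the Seifert surface

**Flat form.** Draw the link diagram in the plane $y=0$. Its Seifert circles bound disjoint disks in $y\le0$ that meet the plane at right angles. The surface $S$ consists of these disks and one half-twisted band per crossing.

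Shrink each disk to a thin strip along an arc of its boundary that contains all its band attachments. Near each attachment, tilt the strip into the plane, away from the band. Between consecutive attachments the strip then makes at most one half twist. Thus $S$ is isotopic to the flat thickening of a plane graph, with at most one half twist per edge (compare Ref. [12]).

Record each half twist by a marked vertex of degree two, with its sign. We obtain a simple plane graph with degrees between one and three and with at most $6n$ edges.

Extend this graph to a triangulation. By the Koebe circle packing theorem [13], after a plane isotopy the vertices are centers of disks with disjoint interiors, and each edge is the straight segment between the centers of two tangent disks. Discard the added vertices and edges, and rotate so that no edge has constant $x$.

Lift each vertex to the paraboloid $y=x^2+z^2$, and join adjacent vertices by straight segments. Call the resulting spatial graph $\Gamma$. It projects injectively onto the plane drawing. Its thickening by ribbons that lie flat in projection, except at the marked vertices, is therefore still isotopic to $S$.

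**Lemma S2** (after Ref. [8]). *Take $N$ segments of $\Gamma$ and a finite set $X$ of interior points of segments. There is a nonempty open set of planes, each of which meets at most $9\sqrt N$ of these segments and has at most $\frac34|X|+1$ points of $X$ on either side.*

*Proof.* The projective map $(x,y,z)\mapsto(2x,y-1,2z)/(y+1)$ sends $\{y>x^2+z^2\}$ to the open unit ball. It sends the disks, lifted to the paraboloid, to spherical caps.

The image of $X$ has a centerpoint: every plane through it has at most $\frac34|X|$ points strictly on either side. Move this point to the origin by a projective automorphism of the ball. Such a map preserves planes and caps.

The endpoints of the $N$ segments belong to at most $2N$ caps, of angular radii $\theta_j$. Comparing areas gives $\sum_j\sin^2(\theta_j/2)\le1$. A uniformly random plane through the origin meets cap $j$ with probability at most $2\sin(\theta_j/2)$. By the Cauchy–Schwarz inequality, it meets at most $2\sqrt{2N}$ caps on average.

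Choose a plane that meets at most this many caps and contains no vertex, and no point of $X$ other than possibly the origin. If it separates the endpoints of a segment, it meets one of their two tangent caps. It therefore meets at most $6\sqrt{2N}<9\sqrt N$ segments. All nearby planes have the stated properties. ∎

**Cells and tangles.** Start from a tetrahedron with no vertical face that contains $\Gamma$ in its interior, and cut it repeatedly by planes. The convex pieces are *cells*. The points where $\Gamma$ crosses the boundary of a cell are its *ends*.

We use only nonvertical planes that miss all vertices and earlier ends. We also require the $x$ coordinates of the ends to differ from one another and from those of the vertices. These conditions exclude only a null set of planes, because no segment has constant $x$ and no two segments are collinear.

A *tangle* is a cooriented surface in a horizontal slab that meets the top and bottom in thin vertical ribbons parallel to the $xz$ plane. On each face, order these ribbons lexicographically by the coordinates $(x,y)$ of their centers. Tangles are *equivalent* if they are isotopic with the ends keeping this form and order.

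Ordered configurations form a convex set. Hence an order-preserving braid is trivial, and tangles can be stacked regardless of the exact positions of their ends. To read off crossings, we tilt the projection so that its horizontal coordinate is $x+\varepsilon y$, with $\varepsilon>0$ sufficiently small.

For a cell $C$, define the tangle $T(C)$ by taking the ribbons along $\Gamma\cap C$ and continuing each end vertically, away from $C$. All ribbons lie flat in projection except at marked vertices.

A *splitter* is a braid of ribbons that divides an ordered set into front, middle and back groups and moves them to three disjoint ranges of $y$. Ribbons of one group do not cross in projection. At each crossing between groups, the order in $y$ is the order of the groups. A splitter is determined up to isotopy by the partition and the end positions: push the groups apart along the viewing direction, after which each is a trivial braid. A *merger* is a splitter traversed in reverse.

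**Lemma S3.** *Let a plane cut $C$ into a lower cell $C_-$ and an upper cell $C_+$. Then $T(C)$ is equivalent to the following stack, listed from bottom to top:*

$$\text{splitter},\quad T(C_-),\quad\text{merger},\quad\text{splitter},\quad T(C_+),\quad\text{merger}.\tag{S2}$$

*Each $T(C_\pm)$ is attached to the middle group. The other two groups pass in front of it and behind it.*

*Proof.* Let $Q_\pm$ be the convex projection of $C_\pm$ to the $xy$ plane. Consider an upward end of $C$ that belongs to $C_-$. The vertical line through it meets $C$ only at or below that end, hence only below the cutting plane. So the line misses $Q_+$. Likewise, the line through a downward end of $C$ that belongs to $C_+$ misses $Q_-$.

Translate $C_+$ upward, inserting a vertical piece into each ribbon that was cut. The inserted pieces lie between the two copies of the cutting plane. The lines just considered miss the other cell, and distinct vertical pieces have distinct $x$ coordinates. No collision therefore occurs. No segment is vertical in projection, so no ribbon doubles back and the ribbons stay flat. Continue until a horizontal plane separates the cells.

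Above this plane we have $T(C_+)$, which lies over $Q_+$, together with vertical ribbons outside $Q_+$. By convexity, each of these ribbons can be moved arbitrarily far in at least one of the directions $\pm y$ without meeting $Q_+$. Do so in the interior of the upper slab. The projection does not change, and we obtain a splitter below $T(C_+)$ and a merger above it. The lower slab is treated in the same way. ∎

## C. Cables

Let $w$ be a positive integer. A *$w$-port* is a horizontal square $[0,2w]^2$ near which the field is independent of $z$ and is a product of translates of $\psi$ or $\bar\psi$. The translates are centered at distinct points of the grid $\{1,\dots,w\}^2$.

**Lemma S4.** *Any splitter on at most $w^2$ ribbons is realized by a field in a box of size $2w\times8w\times9w$, tame with an absolute constant. The field equals $1$ near the boundary, except at one bottom $w$-port and three top $w$-ports. The grid positions in all four ports can be prescribed.*

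*Proof.* We use nine moves. Each takes height $w$ and interpolates linearly between two configurations, with a fixed smooth ramp in $z/w$ that is constant near both ends. The centers $(X_j(z),Y_j(z))$ will move by $O(w)$ and stay at least $1/3$ apart. Set

$$F=\prod_j\psi_j\big(x-X_j(z),\,y-Y_j(z)\big),\qquad\psi_j\in\{\psi,\bar\psi\}.\tag{S3}$$

At each point at most one factor differs from $1$, and the first two derivatives of $X_j,Y_j$ are bounded. So $F$ is tame with an absolute constant.

Number the groups $i=0,1,2$ by increasing final $y$. The first three moves shift group $i$ by $-i/3$ in $x$, then by $3wi$ in $y$, and then back by $i/3$ in $x$. In the first move, a ribbon can cross only ribbons of a lower group that precede it in its own column, and these have smaller $y$. The second move has no crossings. From then on the groups occupy disjoint ranges of $y$. All crossings are therefore as required.

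It remains to carry each group to its prescribed positions while preserving its order. We use the packing procedure of mesh routing [14]. The *packed* configuration puts the ribbon of rank $r=0,1,\dots$ at

$$\big(1+\lfloor r/w\rfloor,\ 1+(r\bmod w)\big).$$

A column of any configuration holds at most $w$ consecutive ranks, so its ribbons have at most two target columns. The packed configuration is reached in three moves:

1. In each column with two target columns, shift the ribbons with the larger target by $+1/2$ in $x$.
2. Move every ribbon to its target $y$.
3. Move every ribbon to its target $x$.

The order of $x+\varepsilon y$ is the rank order at both ends of each move, and hence throughout. In moves 1 and 3, distinct rows are at least $1$ apart and gaps within a row stay at least $1/2$. In move 2, distinct columns are at least $1/2$ apart and gaps within a column stay at least $1$. Three further moves of this kind, run backward, reach the prescribed positions. ∎

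A *block* for a tangle $T$ is a tame field on an axis-parallel box with $S(F)$ equivalent to $T$. We require $F=1$ near the boundary, except at one port on the top face and one on the bottom face. Each port lies at the corner of least $x$ and $y$. A block extends to any larger box, by padding with $1$ and prolonging the top ribbons. After padding, a $w$-port is also a $w'$-port for any $w'\ge w$.

**Lemma S5.** *There are absolute constants $\kappa,M_0$ with the following property. In Lemma S3, suppose that the ends of $C$ and the new cut points number at most $w^2$ together. Suppose $T(C_\pm)$ have $M$-tame blocks with $w$-ports in boxes of sides $(a_\pm,b,c)$, where $M\ge M_0$ and the first side lies along any one chosen axis. Then $T(C)$ has an $M$-tame block with $w$-ports in a box of sides*

$$(a_-+a_++\kappa w,\ \ b+\kappa w,\ \ c+\kappa w).$$

*Proof.* First build an empty model of the stack (S2) at scale $w=1$, inside a large cube of side $\kappa$. It has two cubes of side $6$ for the tangles and four boxes for the splitters and mergers. Eleven untwisted tubes of square cross section join the ports as in Lemma S3. Two of them lead to the ports of the outer cube.

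Apply an isotopy of the outer cube, fixed on its boundary, that moves the six inner boxes by translations and drags the tubes along. Use it to line up the two tangle cubes along the chosen axis. These cubes then have four distinct midplanes, which we arrange to miss the other four boxes and all ports. By thinning and straightening the tubes, we make each tube cross these planes as a perpendicular straight prism, away from their lines of intersection. Fix one such model for each of the three axes.

Now scale the model by $w$. Cut it along the four midplanes and insert slabs of thicknesses $a_-,a_+,b,c$, prolonging the tubes straight through them. The tangle cubes become boxes of sides $(a_\pm+6w,b+6w,c+6w)$. Fill them with the given blocks, suitably padded. Fill the other four boxes by Lemma S4, with matching positions and coorientations. Transport the port field along each tube, and put $F=1$ everywhere else.

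A scaled tube has a parametrization $\xi\mapsto w\,\Theta(\xi/w)$, with $\Theta$ taken from a fixed finite list. This map and its inverse have first and second derivatives bounded independently of $w$. Straight prolongation does not affect tameness. So outside the two given blocks, $F$ is $M_0$-tame for an absolute $M_0$. The given blocks are only translated and padded, so they remain $M$-tame.

Compressing the inserted slabs and undoing the isotopy returns the stack (S2). Hence $S(F)$ is equivalent to $T(C)$. ∎

## D. Packing into linear volume

We now prove Proposition S1. For a cell that meets $N\ge1$ segments and has $m$ ends, define

$$s=N+m^{7/4},\qquad w=\lceil4s^{2/7}\rceil,\qquad\Phi(s)=2s-s^{21/22}.$$

For $s\ge1$, the function $\Phi$ is increasing and $s\le\Phi(s)\le2s$.

**Claim.** *There are absolute constants $M$ and $\Lambda\ge1$ such that $T(C)$ has an $M$-tame block with $w$-ports in every box of volume at least $\Lambda\Phi(s)$ whose longest side is at most $8$ times its shortest.*

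We use induction on $s$, which takes finitely many values in any bounded interval. The threshold $s_0$ below is absolute and does not depend on $M$ or $\Lambda$.

*Choice of cut.* Let $s\ge s_0$, and apply Lemma S2 to the $N$ segments. If $N\ge s/2$, let $X$ contain one interior point in $C$ of each segment. Otherwise let $X$ be the set of ends. For large $s_0$, both sides of the plane contain points of $X$.

Let $t\le9\sqrt N$ be the number of segments cut inside $C$. Then $m+t\le10s^{4/7}\le w^2$, and

$$N_-+N_+=N+t,\qquad m_-+m_+=m+2t.$$

In the first case, $N_\pm\le\frac34N+1+t$ and $m_\pm\le m+t$. In the second, $m_\pm\le\frac34m+1+t$ and $N_\pm\le N$.

Changing a number of size $O(s^{4/7})$ by $O(s^{1/2})$ changes its $7/4$ power by $O(s^{13/14})$. Also, $m_-^{7/4}+m_+^{7/4}\le(m_-+m_+)^{7/4}$. In both cases we obtain, with an absolute $K$,

$$s_-+s_+\le s+Ks^{13/14},\qquad s_\pm\le\tfrac78s+Ks^{13/14}.\tag{S4}$$

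In particular, $s_\pm<s$ if $s_0$ is large. Put $s'=s+2Ks^{13/14}$. Then $s_-+s_+\le s'$ and $s_\pm\le\frac78s'$. So there are $\alpha_\pm\in[\frac18,\frac78]$ with $\alpha_-+\alpha_+=1$ and $s_\pm\le\alpha_\pm s'$.

Let $c_0=(8/7)^{1/22}-1$. Since $13/14<21/22$, for large $s_0$ we have

$$\frac{\Phi(\alpha_\pm s')}{\alpha_\pm}\le\Phi(s)+4Ks^{13/14}-c_0s^{21/22}\le\Phi(s)\Big(1-\frac{c_0}{4}s^{-1/22}\Big).\tag{S5}$$

*Choice of boxes.* Let the given box have sides $a,b,c$, with $a$ the longest. Its volume is at least $s$, so each side is at least $s^{1/3}/4$. Put

$$\eta=4\kappa w\,s^{-1/3}=O(s^{-1/21}).$$

Assign to $C_\pm$ the box with sides $(1-\eta)(\alpha_\pm a,b,c)$. Its aspect ratio is at most $8$, because $\alpha_\pm a$, $b$ and $c$ all lie in $[a/8,a]$.

For large $s_0$ we have $3\eta\le\frac{c_0}4s^{-1/22}$. By Eq. (S5), this box then has volume at least

$$(1-3\eta)\,\alpha_\pm\Lambda\Phi(s)\ge\Lambda\Phi(\alpha_\pm s')\ge\Lambda\Phi(s_\pm).$$

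The induction hypothesis gives $M$-tame blocks for $T(C_\pm)$, with ports no larger than $w$. Since $\kappa w\le\eta\min(a,b,c)$, Lemma S5 assembles them inside the given box, with the same $M$.

*Base case.* If $s<s_0$, the diagram of $T(C)$ consists of boundedly many straight segments and vertical rays, any two of which cross at most once. Including crossing data, twist marks and coorientations, there are finitely many such diagrams up to plane isotopy. Fix a block for each by Eq. (S1). Choose $M\ge M_0$ so that all these blocks are $M$-tame. Choose $\Lambda$ so that each fits in a cube of side $\Lambda^{1/3}/4$. This proves the claim.

The initial tetrahedron has $m=0$ and $s\le6n$, and its tangle is $S$. Since $\Phi(s)\le12n$, Proposition S1 follows. ∎

## E. Lattice model and stability under perturbations

**Proof of Theorem 1.** We combine polynomial approximation with quantitative transversality, as is done for hypersurfaces in Ref. [15].

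Extend $F$ periodically, and identify its cube with the Brillouin zone by $(x,y,z)=\ell\mathbf k/2\pi$. Gradients below refer to $(x,y,z)$. The Jackson kernel of degree at most $R$ is a nonnegative trigonometric polynomial with unit mass and first absolute moment $O(1/R)$ [16]. Let $f$ be the convolution of $F$ with this kernel in each component of $\mathbf k$. Then $f$ has range $R$, $|f|\le M$, and

$$|f-F|+|\nabla(f-F)|=O(M\ell/R).$$

Using the off-diagonal form of Ref. [5], set

$$H(\mathbf k)=\frac1M\begin{pmatrix}0&1\\ f(\mathbf k)&0\end{pmatrix}.\tag{S6}$$

Then $\|H\|\le1$ and $M^2\Delta_H=f$.

Let $V$ satisfy Eq. (3) with $\delta\le1$, and put $G=M^2\Delta_{H+V}$. Since $\Delta$ is quadratic in the matrix entries,

$$|G-f|+|\nabla(G-f)|=O\big(M^2\delta(1+R/\ell)\big).$$

The ratio $R/\ell$ lies between $A(12\Lambda)^{-1/3}$ and $(A+1)(12\Lambda)^{-1/3}$. We can therefore choose first $A$ large and then $\delta$ small, both independent of the link, so that

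$$|G-F|+|\nabla(G-F)|\le\frac1{2M}.$$

Consider $F_\tau=F+\tau(G-F)$ for $0\le\tau\le1$. By tameness, $\sigma(\nabla F_\tau)\ge1/(2M)$ wherever $F_\tau=0$. Likewise, $|\nabla\,\mathrm{Im}F_\tau|\ge1/(2M)$ wherever $F_\tau\in(-\infty,0]$.

Each $F_\tau$ is thus transverse to the half-line and to its endpoint. The sets $S(F_\tau)$ form a smooth family of compact embedded surfaces with boundaries $F_\tau^{-1}(0)$. The isotopy extension theorem shows that $H+V$ realizes $(L,S)$. ∎

**Proof of the Corollary.** Extend $F$ by $1$ to $\mathbb R^3$, and let $Z=F^{-1}(0)$. For $p,q\in Z$, Taylor's theorem gives $|\nabla F(p)(q-p)|\le\frac M2|q-p|^2$. Since $\sigma(\nabla F(p))\ge1/M$,

$$\mathrm{dist}(q-p,\,T_pZ)\le\tfrac12M^2|q-p|^2 .$$

By Federer's criterion for the reach [17], the open normal tube of radius $M^{-2}$ about $Z$ is embedded. Its volume is $\pi M^{-4}\,\mathrm{length}(Z)$, and it lies in a cube of side $\ell+2$. Rescaling by $M^2$ gives a unit-radius rope of length at most $M^6(\ell+2)^3/\pi=O(n)$, in a cube of side $O(n^{1/3})$. ∎

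## F. Lower bounds on the range

**Proof of Theorem 2.** (a) The ELs lie in a ball, which lifts to $\mathbb R^3$ with the same link type. For a generic vector $\mathbf e$, the height $\mathbf e\cdot\mathbf k$ is a Morse function on the lifted link. Its critical points solve

$$\mathrm{Re}\,\Delta=\mathrm{Im}\,\Delta=\mathbf e\cdot(\nabla\mathrm{Re}\,\Delta\times\nabla\mathrm{Im}\,\Delta)=0 .$$

These solutions are nondegenerate. The first two gradients span the normal plane of the link, and the third function has a simple zero along the link.

In the variables $e^{ik_j}$, the three functions are Laurent polynomials whose exponents lie in cubes of sides $4R$, $4R$ and $8R$. Bernstein's theorem [18] bounds the number of isolated solutions in $(\mathbb C\setminus\{0\})^3$ by the normalized mixed volume

$$3!\,(4R)(4R)(8R)=768R^3 .$$

Half of the critical points are maxima, so the bridge number is at most $384R^3$.

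The connected sum of $j=\lfloor n/3\rfloor$ trefoils has at most $n$ crossings. Its bridge number is $j+1>n/3$ [19], which gives the second statement.

(b) Hamiltonians of range $R$ form a real normed space of dimension $D=8(2R+1)^3$. Two $\mu$-stable realizations of different links are more than $\mu$ apart. The balls of radius $\mu/2$ about them are disjoint and lie in the ball of radius $1+\mu/2$. Comparing volumes gives at most $(1+2/\mu)^D$ links. ∎

## G. Interferometric detection

**Proof of Theorem 3.** Put $U=e^{-iH/2}$. Since $\|H\|\le1$, the operation $U'=e^{-1/2}U$ is a contraction, and $\|U-1\|\le e^{1/2}-1<2/3$.

Measure on the grid $\mathbf k_{\mathbf j}=2\pi\mathbf j/(3R)$, with $\mathbf j\in\{0,\dots,3R-1\}^3$. Score each heralded photon $\pm1$ according to its output port, and $0$ if it is lost. The mean score is given by Eq. (4).

Use $O(\mu^{-2}\log(2R/\beta))$ photons for each of the $8(3R)^3$ combinations of setting and momentum. By Hoeffding's inequality and a union bound, with probability at least $1-\beta$ the estimates satisfy $\|\hat U-U\|\le\mu/216$ at every grid point.

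The power series of the logarithm is $4$-Lipschitz on $\|U-1\|\le3/4$. It returns $\log U=-iH/2$, because $\|H/2\|<\ln2$. Hence $\hat H_{\mathbf j}=2i\log\hat U(\mathbf k_{\mathbf j})$ is within $\mu/27$ of $H(\mathbf k_{\mathbf j})$.

Let $\mathcal F_R(k)=\sum_{|r|<R}(1-|r|/R)e^{irk}\ge0$ be the Fejér kernel, and let $W=2\mathcal F_{2R}-\mathcal F_R$ be the de la Vallée Poussin kernel. Define

$$\hat H(\mathbf k)=\frac1{(3R)^3}\sum_{\mathbf j}\hat H_{\mathbf j}\prod_{\nu=x,y,z}W(k_\nu-k_{\mathbf j,\nu}).\tag{S7}$$

The Fourier coefficients of $W$ equal $1$ for $|r|\le R$ and $0$ for $|r|\ge2R$. So $\hat H$ has range $2R$. Every alias of a frequency $|r|\le R$ on this grid has modulus at least $2R$, so Eq. (S7) reproduces $H$ from exact samples.

Each of the two Fejér kernels has mean $1$ on every translate of the one-dimensional grid. The mean of $|W|$ there is therefore at most $3$. It follows that

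$$\|\hat H-H\|\le3^3\cdot\frac{\mu}{27}=\mu .$$

By $\mu$-stability, $\hat H$ realizes the same pair as $H$.

For the lower bound, suppose that a protocol uses $P$ photons with at most $Q$ outcomes each, possibly with adaptive settings. Suppose that it succeeds with probability at least $2/3$ on the models of each of the $\Omega(2^n)$ knots with $n$ crossings [7]. Fix its internal randomness so that the success probability, averaged over these knots, is still at least $2/3$. The protocol now has at most $Q^P$ possible outputs, and these must include at least two thirds of the knots. Thus $Q^P=\Omega(2^n)$, and $P=\Omega(n)$. ∎
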